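\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem \ref{mainthm}}
\newtheorem*{maincor}{Corollary \ref{groups}}
\newtheorem*{secondprop}{Proposition \ref{inject}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{On the Fundamental Group at Infinity of a Kazhdan Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two old questions ask whether every finitely presented group $G$ is semistable at infinity, and whether $H^2(G;\Z G)$ is always free abelian. We prove that both answers are ``yes'' when $G$ has Kazhdan's property (T). More generally, every infinite connected cover of a finite presentation complex of a Kazhdan group is semistable at infinity, with a linear bound that does not depend on the cover. We also show that $H^2(G;\Z G)=0$ for a finitely presented Kazhdan group whose second $\ell^2$--Betti number vanishes.
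\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an infinite, connected, locally finite complex, exhausted by compact sets $C_1\subset C_2\subset\cdots$. A proper ray in $X$ provides base points for an inverse sequence
\begin{equation}\label{tower}
\pi_1(X-C_1)\longleftarrow\pi_1(X-C_2)\longleftarrow\pi_1(X-C_3)\longleftarrow\cdots .
\end{equation}
We call $X$ \emph{semistable at infinity} if, for every proper ray and every $i$, the images of the groups $\pi_1(X-C_j)$ in $\pi_1(X-C_i)$ are the same for all large $j$. When $X$ has one end, this holds if and only if any two proper rays are properly homotopic \cite{mihalik:extension}, \cite[Chapter 16]{geoghegan}. In that case (\ref{tower}) is independent of the ray up to pro-isomorphism, so $X$ has a well-defined fundamental group at infinity.

\begin{example}\label{telescope}
The infinite cyclic cover of the presentation complex of $\langle a,t\mid tat^{-1}=a^2\rangle$ is a bi-infinite telescope of degree two maps of the circle. At one of its ends, (\ref{tower}) is the sequence $\Z\xleftarrow{2}\Z\xleftarrow{2}\cdots$. Thus a cover of a finite complex need not be semistable at infinity.
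\end{example}

A finitely presented group is called semistable at infinity if the universal cover of a finite presentation complex is. The choice of presentation does not matter. Here is some of what is known.

\begin{remark}\label{GM}
If a finitely presented group $G$ is semistable at infinity, then $H^2(G;\Z G)$ is free abelian (Geoghegan--Mihalik \cite{geoghegan_mihalik}).
\end{remark}

\begin{remark}
Semistability holds for groups with an infinite, finitely generated, normal or commensurated subgroup of infinite index \cite{mihalik:extension,conner_mihalik}. It also holds for one-relator groups \cite{mihalik_tschantz}.
\end{remark}

\begin{remark}
It holds for hyperbolic groups, by work that was completed in \cite{swarup}, for many relatively hyperbolic groups \cite{mihalik_swenson}, and for cubulated groups \cite{shepherd}.
\end{remark}

These results are partial answers to the following question, which is discussed at length in \cite{geoghegan}. Its second half is usually attributed to H~Hopf.

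\begin{question}\label{quest}
Is every finitely presented group $G$ semistable at infinity? Is $H^2(G;\Z G)$ always free abelian?
\end{question}

We settle both halves for groups with property (T). We do not settle them for arbitrary groups. Under property (T) much more is true than the question asks, since the behavior in Example \ref{telescope} cannot occur in any cover.

\begin{maintheorem}
Let $K$ be the complex of a finite presentation of a group with property (T). Then every infinite connected cover of $K$ has one end and is semistable at infinity.
\end{maintheorem}

The statement about ends is well known \cite{niblo_roller}. Our proof is quantitative. There is a constant $C$, depending only on $K$, such that loops in the unbounded component of the complement of a ball of radius $Cn$ can be pushed arbitrarily far away without entering the concentric ball of radius $n\geq1$.

Following Mihalik \cite{mihalik:fg}, a finitely generated group is called semistable at infinity if its Cayley graph becomes so after 2--cells are attached along all translates of some finite set of relations.

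\begin{maincor}
Every infinite discrete group $G$ with property (T) is semistable at infinity. If $G$ is finitely presented, then $H^2(G;\Z G)$ is free abelian.
\end{maincor}

No curvature condition, splitting or normal subgroup is assumed here. For instance, the corollary applies to all infinite quotients of a non-elementary hyperbolic Kazhdan group, and every countable group embeds in one of these \cite{olshanskii}. The proof needs the vanishing of first cohomology only for a restricted class of unitary representations, so it also covers some groups without property (T) (Corollary \ref{commuting}). In addition we obtain an upper bound on $H^2(G;\Z G)$.

\begin{secondprop}
Let $G$ be an infinite, finitely presented group with property (T). Then $H^2(G;\Z G)\to H^2(G;\ell^2G)$ is injective. If $b_2^{(2)}(G)=0$, then $H^2(G;\Z G)=0$.
\end{secondprop}

The idea of the main proof is to read semistability as a statement about extending sections of covering spaces inward from infinity. We replace a section by a harmonic function, show that its energy decays exponentially, and round it back to a section.

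Several ingredients have precedents. Harmonic functions detect ends in Gromov's proof of Stallings' theorem \cite{kapovich}. That property (T) persists for partially defined actions is known from Shalom \cite{shalom}, Fisher--Margulis \cite{fisher_margulis} and Ozawa \cite{ozawa}, and Lemma \ref{gap} is a statement of this kind. Kun \cite{kun} and Kun--Thom \cite{kun_thom} smooth and then round characteristic functions in sofic approximations of Kazhdan groups. The closest topological result that we know is due to Bader and Sauer \cite{bader_sauer}. They deduce from property (T) a linear cofilling inequality for integral 2--coboundaries in finite covers. Corollary \ref{cofill} is a counterpart for infinite covers and arbitrary coefficients.

\section{Sections Near Infinity}

Fix a finite presentation $\Gamma=\langle S\mid R\rangle$ with presentation complex $K$. Let $k=|S|$, and let $\ell\geq2$ be an upper bound for the lengths of the relators. Let $X\to K$ be an infinite connected cover. Its vertex set $V$ is a transitive right $\Gamma$--set. There is an edge $(x,s)$ from $x$ to $xs$ for each $s\in S$, and a 2--cell $(x,r)$ based at $x$ for each $r\in R$.

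For a finite set $B\subset V$, let $X_B$ be the largest subcomplex of $X$ with no vertex in $B$. Let $N_t(B)$ be the set of vertices at distance at most $t$ from $B$ in the 1--skeleton. Note that
\begin{equation}\label{growth}
|N_t(B)|\leq(2k+1)^t|B| .
\end{equation}

We say that $X$ has the \emph{extension property with constant $C$} if the following holds. Let $B\subset D$ be finite subsets of $V$, let $p\colon E\to X_B$ be a covering of any degree, and let $\sigma$ be a section of $p$ over $X_D$. Then there are a set $B'$ with $B\subset B'\subset V$ and a section $\tau$ of $p$ over $X_{B'}$ such that
\begin{enumerate}
\item[(i)] $\tau(x)=\sigma(x)$ for all but finitely many vertices $x$;
\item[(ii)] $|B'|\leq C|B|$;
\item[(iii)] $B'\subset B^+$, where $B^+=N_{C\log(1+|B|)}(B)$.
\end{enumerate}
The point is that $B^+$ depends on neither $D$ nor $E$. We allow $B$ to be empty, in which case $B'$ is empty too.

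\begin{proposition}\label{criterion}
If $X$ has the extension property, then it has one end and is semistable at infinity. More precisely, let $U_B$ denote the infinite component of $X_B$. Then for every finite $D\supset B^+$ and every $v\in U_D$, the groups $\pi_1(U_{B^+},v)$ and $\pi_1(U_D,v)$ have the same image in $\pi_1(U_B,v)$.
\end{proposition}

\begin{proof}
Let $D\subset V$ be finite. The trivial covering $X\times\pi_0(X_D)\to X$ has a section over $X_D$ which records the component containing a given point. Apply the extension property with $B=\emptyset$. We get a section over all of $X$, whose second coordinate is necessarily constant. By (i), one component of $X_D$ contains all but finitely many vertices. Hence $X$ has one end.

Now let $B$ be finite and $D\supset B^+$. Let $H$ be the image of $\pi_1(U_D,v)$ in $\pi_1(U_B,v)$. Let $E\to X_B$ be the covering which corresponds to $H$ over $U_B$ and is the identity over the finite components. By the lifting criterion it has a section $\sigma$ over $U_D$ taking $v$ to the base point. Moreover $U_D=X_{D'}$, where $D'$ is the finite set of vertices not in $U_D$.

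The extension property gives a section $\tau$ over $U_{B^+}$. It agrees with $\sigma$ at some vertex of the connected complex $U_D$, hence on all of $U_D$, and in particular at $v$. So every loop in $U_{B^+}$ based at $v$ lifts to a loop at the base point of $E$, and therefore represents an element of $H$. The opposite inclusion is clear. Taking $v$ far out on a proper ray shows that the images in (\ref{tower}) stabilize.
\end{proof}

If $B$ is a ball of radius $n\geq1$, then by (\ref{growth}) the set $B^+$ lies in a concentric ball whose radius is a constant multiple of $n$. This is the linear bound mentioned in the introduction. Condition (ii) was not needed for it, but has a consequence of its own.

\begin{corollary}\label{cofill}
Suppose that $X$ has the extension property with constant $C$. Let $A$ be any abelian group, and let $a$ be a finitely supported $A$--valued 1--cochain on $X$ with coboundary $z$. Then there is a finitely supported 0--cochain $b$ such that
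\[
|\supp(a-db)|\leq 2kC\,|\supp z| .
\]
\end{corollary}

\begin{proof}
Let $B$ be the set of base vertices of the cells in $\supp z$. Then $a$ is a cocycle on $X_B$. It defines a covering $E\to X_B$ with vertex set $(V-B)\times A$, in which the lift of $(x,s)$ starting at $(x,c)$ ends at $(xs,c+a(x,s))$. Away from a finite set, $x\mapsto(x,0)$ is a section.

Write the section given by the extension property as $\tau(x)=(x,b(x))$, and put $b=0$ on $B'$. By (i), $b$ is finitely supported. We have $a=db$ on $X_{B'}$, and at most $2k|B'|$ edges lie outside $X_{B'}$.
\end{proof}

\section{The Groups}

We use two standard facts about a discrete group $\Gamma$ with property (T) and finite generating set $S$ \cite{BHV}. First, there is a constant $\kappa_0$ such that $\|v\|^2\leq\kappa_0\sum_{s\in S}\|\pi(s)v-v\|^2$ in every unitary representation $\pi$ without nonzero invariant vectors. Second, $H^1(\Gamma;\pi)=0$ for every unitary representation $\pi$.

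\begin{theorem}\label{mainthm}
Let $K$ be the complex of a finite presentation of a group with property (T). Then every infinite connected cover of $K$ has one end and is semistable at infinity.
\end{theorem}

By Proposition \ref{criterion}, this follows from the last sentence of the next theorem. Let $\lambda_V$ be the representation of $\Gamma$ on $\ell^2(V)$. We say that a unitary representation $\pi$ of $\Gamma$ is \emph{dominated by $V$} if $\|\pi(\mu)\|\leq\|\lambda_V(\mu)\|$ for every finitely supported probability measure $\mu$ on $\Gamma$.

\begin{theorem}\label{general}
Let $\Gamma$, $K$, $X$ and $V$ be as in Section 2. Suppose that
\begin{enumerate}
\item[(a)] $\lambda_V$ has no almost invariant vectors, and
\item[(b)] $H^1(\Gamma;\pi)=0$ for every unitary representation $\pi$ dominated by $V$.
\end{enumerate}
Then $X$ has the extension property. If $\Gamma$ has property (T), then all infinite connected covers of $K$ have the extension property with the same constant.
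\end{theorem}

We draw two consequences before giving the proof.

\begin{corollary}\label{groups}
Every infinite discrete group $G$ with property (T) is semistable at infinity. If $G$ is finitely presented, then $H^2(G;\Z G)$ is free abelian.
\end{corollary}

\begin{proof}
If $G$ is finitely presented, apply Theorem \ref{mainthm} to the universal cover and use Remark \ref{GM}. In general, Shalom \cite{shalom} proved that $G$ is a quotient of a finitely presented group $\Gamma$ with property (T). The cover of $K$ corresponding to the kernel is a Cayley graph of $G$ with 2--cells attached along the translates of finitely many relations. Theorem \ref{mainthm} applies to it.
\end{proof}

The proof of the next corollary is a form of Popa's spectral gap argument \cite{popa}.

\begin{corollary}\label{commuting}
Let $G$ be finitely presented, with subgroups $G_0\leq G_1\leq\dots\leq G_n=G$. Suppose that $G_0$ is non-amenable, and that it has either property (T) or a non-amenable centralizer in $G$. Suppose also that each $G_{i+1}$ is generated by elements $g$ for which $G_i\cap gG_ig^{-1}$ is non-amenable. Then $G$ is semistable at infinity and $H^2(G;\Z G)$ is free abelian.
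\end{corollary}

\begin{proof}
We apply Theorem \ref{general} with $V=\Gamma=G$. Condition (a) holds because $G$ is non-amenable. For (b), consider an affine isometric action whose linear part $\pi$ is dominated by $G$. We must find a fixed point.

By Kesten's criterion, every non-amenable subgroup $A$ carries a finitely supported probability measure $\mu$ with $\|\lambda_G(\mu)\|<1$. The affine map $T_\mu(v)=\sum\mu(a)\,a\cdot v$ is then a strict contraction, so it has a unique fixed point. Consequently $A$ fixes at most one point, and the centralizer of $A$ fixes at least one.

In either case of the hypothesis, then, $G_0$ fixes a point $v$. Suppose that $G_i$ fixes $v$ and that $G_i\cap gG_ig^{-1}$ is non-amenable. This intersection fixes both $v$ and $g\cdot v$, so $g\cdot v=v$. By induction $G$ fixes $v$. Now use Proposition \ref{criterion} and Remark \ref{GM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
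Let $F$ be the free group on $S$, and let $\pi$ be a unitary representation of $F$ on $\cH$. A vector $\omega=(\omega_s)\in\cH^S$ determines a unique cocycle $c_\omega\colon F\to\cH$ with $c_\omega(s)=\omega_s$. Put
\[
dv=(\pi(s)v-v)_{s\in S},\qquad
\delta\omega=\sum_{s\in S}(\pi(s)^{-1}\omega_s-\omega_s),\qquad
d'\omega=(c_\omega(r))_{r\in R}.
\]
The operator $\delta$ is the adjoint of $d$. Suppose that $\pi$ factors through $\Gamma$ and that $H^1(\Gamma;\pi)=0$. If $d'\omega=0$, then $c_\omega$ descends to $\Gamma$, so $\omega=dv$ for some $v$, and $\|\omega\|^2=\langle v,\delta\omega\rangle$. For such $\pi$ we therefore have
\begin{equation}\label{noharm}
d'\omega=0\ \text{ and }\ \delta\omega=0\quad\Longrightarrow\quad\omega=0 .
\end{equation}

A right $F$--set $Y$ is the vertex set of a graph with edges $(y,s)$ from $y$ to $ys$, and $F$ acts on functions by $(\pi(w)u)(y)=u(yw)$. The formulas above make sense for arbitrary functions. We have $du(y,s)=u(ys)-u(y)$, and $d'\omega(y,r)$ is the signed sum of $\omega$ along the path labelled $r$ which starts at $y$. In particular $d'du(y,r)=u(yr)-u(y)$.

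In this notation, (a) says that for some $\kappa_0\geq1$,
\begin{equation}\label{poincare}
\|g\|^2\leq\kappa_0\|dg\|^2\qquad\text{for all }g\in\ell^2(V).
\end{equation}
If $\Gamma$ has property (T), this holds with one $\kappa_0$ for all infinite transitive $V$, and (b) holds as well.

Let $B\subset V$ be finite and let $p\colon E\to X_B$ be a covering. Write $E^0$ for its vertex set and $E_x$ for the fiber over $x\in V$, with $E_x=\emptyset$ for $x\in B$. The edges of $E$ are labelled by $S$. A vertex of $E$ lacks an incoming or outgoing edge with a given label only when the corresponding edge of $X$ leads to $B$. For each such missing edge we attach a branch of the Cayley tree of $F$. The result is the graph of a right $F$--set $Y\supset E^0$.

For $x\in V$ let $\rho(x)$ be the distance from $x$ to $B$, which is $\infty$ if $B$ is empty. Define the \emph{depth} of $y\in Y$ to be $\rho(y)=\rho(p(y))$ if $y\in E^0$, and $\rho(y)=0$ otherwise. The depths of adjacent vertices differ by at most $1$. A path in $Y$ labelled by a relator, all of whose vertices have positive depth, is a lift of the boundary of a 2--cell of $X_B$. Hence it is closed.

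For a function $u$ on $Y$ which vanishes off $E^0$, let $\bar u(x)$ be its $\ell^2$--norm on $E_x$. Say that an edge of $Y$ \emph{lies over} the edge $(x,s)$ of $X$ if it is labelled $s$ and either starts in $E_x$ or ends in $E_{xs}$. Every edge with an endpoint in $E^0$ lies over exactly one edge of $X$. Let $\overline{du}(e)$ be the $\ell^2$--norm of $du$ on the edges lying over $e$. Whenever $\bar u$ is finite, the triangle inequality gives
\begin{equation}\label{kato}
|d\bar u(e)|\leq\overline{du}(e)\qquad\text{for every edge $e$ of $X$.}
\end{equation}

The group $\Gamma$ need not act on $Y$. Nevertheless (b) yields a spectral gap at large depth.

\begin{lemma}\label{gap}
There are an integer $L\geq\ell$ and a constant $\kappa$, independent of $B$ and $E$, with the following property. If $\omega\in\ell^2(Y\times S)$ vanishes at all $(y,s)$ with $\rho(y)\leq L$, then
\[
\|\omega\|^2\leq\kappa\left(\|\delta\omega\|^2+\|d'\omega\|^2\right).
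\]
If $\Gamma$ has property (T), then $L$ and $\kappa$ are also independent of $X$.
\end{lemma}

We assume the lemma for the moment and prove it last. Below, the constants $C_i$ and $\theta_i$ depend only on the presentation and on $\kappa_0$, $\kappa$ and $L$.

\medskip
\noindent\emph{Step 1: a harmonic function.}
Let $\sigma$ be a section over $X_D$, where $D\supset B$ is finite. Let $f_0\colon Y\to\{0,1\}$ be the characteristic function of $\sigma(V-D)$. Since $\sigma$ is a section, $df_0$ can be nonzero only on edges with an endpoint $\sigma(x)$ such that $x$ is adjacent to $D$. So $df_0$ has finite support.

On functions vanishing off $E^0$, define
\[
Pu(y)=u(y)-\frac1{4k}\delta du(y)=\frac12u(y)+\frac1{4k}\sum_{s\in S}\left(u(ys)+u(ys^{-1})\right)
\]
for $y\in E^0$, and $Pu(y)=0$ otherwise. This operator is self-adjoint on $\ell^2(E^0)$, and $\langle Pu,u\rangle=\|u\|^2-\frac1{4k}\|du\|^2$. By (\ref{poincare}) and (\ref{kato}),
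\[
\kappa_0^{-1}\|u\|^2=\kappa_0^{-1}\|\bar u\|^2\leq\|d\bar u\|^2\leq\|du\|^2\leq4k\|u\|^2 .
\]
Hence $P$ has norm less than $1$ on $\ell^2(E^0)$. As $Pf_0-f_0$ has finite support, the functions
\[
P^nf_0-f_0=\sum_{j<n}P^j(Pf_0-f_0)
\]
converge in $\ell^2(E^0)$. Let $f$ be the pointwise limit of $P^nf_0$, and put $h=df$. Then $Pf=f$, and so
\begin{equation}\label{harmonic}
f-f_0\in\ell^2(E^0),\qquad h\in\ell^2(Y\times S),\qquad \delta h=0\ \text{ on }E^0 .
\end{equation}

The non-negative functions whose sum over each fiber is at most $1$ form a set which contains $f_0$, is preserved by $P$, and is closed under pointwise limits. Therefore
\begin{equation}\label{mass}
f\geq0,\qquad\sum_{y\in E_x}f(y)\leq1\quad\text{for all }x\in V.
\end{equation}
In particular $\bar f\leq1$. Writing $\bar h=\overline{df}$, we also get $\bar h(e)^2\leq2$ for every edge $e$ of $X$.

\medskip
\noindent\emph{Step 2: decay of the energy.}
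For integers $t\geq0$, put
\[
\cE(t)=\sum_{\rho(y)>t}\ \sum_{s\in S}h(y,s)^2=\sum_{\rho(x)>t}\ \sum_{s\in S}\bar h(x,s)^2 .
\]
This is finite by (\ref{harmonic}). Fix $t\geq L$. Let $\omega(y,s)=h(y,s)$ if $\rho(y)>t$, and $\omega(y,s)=0$ otherwise.

Each of the numbers $\delta\omega(y)$ and $d'\omega(y,r)$ is a signed sum of at most $\max(2k,\ell)$ values of $\omega$. The initial vertices of the edges involved have depths differing by at most $\ell$. There are three cases.
\begin{itemize}
\item If all these depths are at most $t$, the sum is zero.
\item If all of them exceed $t$, the sum equals $\delta h(y)$ or $d'h(y,r)$. The first vanishes by (\ref{harmonic}). The second vanishes because $h=df$ and the path labelled $r$ is closed.
\item Otherwise, all these depths lie in the interval $(t-\ell,t+\ell]$.
\end{itemize}
A given edge occurs at most $2+\ell|R|$ times in all the sums together. So the Cauchy--Schwarz inequality and Lemma \ref{gap} give
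\begin{equation}\label{hole}
\cE(t)\leq C_1\left(\cE(t-\ell)-\cE(t+\ell)\right)\qquad(t\geq L).
\end{equation}

We use this twice. First take $t=L$. Since $\bar h^2\leq2$, the right side is at most $2kC_1|N_{L+\ell}(B)|$. The edges of $X$ starting in $N_L(B)$ contribute at most $2k|N_L(B)|$ to $\|\bar h\|^2$. By (\ref{growth}) we conclude that
\begin{equation}\label{total}
\|\bar h\|^2=\|h\|^2\leq C_2|B| .
\end{equation}
The dependence on $D$ has now disappeared. Second, $\cE$ is non-increasing, so (\ref{hole}) implies
\[
\cE(t+\ell)\leq\frac{C_1}{1+C_1}\,\cE(t-\ell)\qquad(t\geq L).
\]
This is the hole-filling device of elliptic regularity theory. Iterating it and using (\ref{total}), we find $\theta_1<1$ such that
\begin{equation}\label{decayE}
\cE(t)\leq C_3|B|\,\theta_1^{\,t}\qquad(t\geq0).
\end{equation}

\medskip
\noindent\emph{Step 3: concentration in the fibers.}
Let $g=1-\bar f\colon V\to[0,1]$. For $x\notin D$ we have $\bar f_0(x)=1$, so $g(x)$ is at most the $\ell^2$--norm of $f-f_0$ on $E_x$. Thus $g\in\ell^2(V)$. By (\ref{kato}), $|dg|\leq\bar h$. Now (\ref{poincare}) and (\ref{total}) give
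\begin{equation}\label{totalg}
\|g\|^2\leq\kappa_0C_2|B| .
\end{equation}

Put $\cG(t)=\sum_{\rho(x)>t}g(x)^2$, and apply (\ref{poincare}) to the function which equals $g$ where $\rho>t$ and vanishes elsewhere. The edges with $\rho>t$ at both endpoints contribute at most $\cE(t)$ to its energy. If $\rho>t$ at exactly one endpoint, then $\rho=t+1$ there. Hence
\[
\cG(t)\leq\kappa_0\,\cE(t)+2k\kappa_0\left(\cG(t)-\cG(t+1)\right),
\]
and so
\[
\cG(t+1)\leq\left(1-\frac1{2k\kappa_0}\right)\cG(t)+\cE(t).
\]
Together with (\ref{decayE}) and (\ref{totalg}), this gives $\theta_2<1$ such that
\begin{equation}\label{decay}
\cE(t)+\cG(t)\leq C_4|B|\,\theta_2^{\,t}\qquad(t\geq0).
\end{equation}

\medskip
\noindent\emph{Step 4: rounding.}
Let
\[
B'=\left\{x\in V \;\middle|\; g(x)\geq\tfrac1{10},\ \text{ or }\ \bar h(x,s)\geq\tfrac1{10}\text{ for some }s\in S\right\}.
\]
This set contains $B$, because $g=1$ on $B$. By (\ref{total}) and (\ref{totalg}), $|B'|\leq100(1+\kappa_0)C_2|B|$. If $B'$ contains a vertex with $\rho>t$, then $\cE(t)+\cG(t)\geq\frac1{100}$. So (\ref{decay}) shows that $B'\subset N_{C_5\log(1+|B|)}(B)$. This proves (ii) and (iii).

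Let $x\notin B'$. By (\ref{mass}),
\[
0.81<\bar f(x)^2=\sum_{y\in E_x}f(y)^2\leq\max_{y\in E_x}f(y).
\]
So there is a point $\tau(x)\in E_x$ with $f(\tau(x))>0.81$. By (\ref{mass}) again, it is the only point of $E_x$ at which $f>\frac12$. If $(x,s)$ is an edge of $X_{B'}$, then
\[
f(\tau(x)s)\geq f(\tau(x))-\bar h(x,s)>0.71,
\]
and therefore $\tau(x)s=\tau(xs)$. Thus $\tau$ defines a section over the 1--skeleton of $X_{B'}$. It extends over the 2--cells because $p$ is a covering. Finally, $f-f_0\in\ell^2(E^0)$, so $f(\sigma(x))>\frac12$ for all but finitely many $x$. This proves (i).

\medskip
\noindent\emph{Step 5: proof of Lemma \ref{gap}.}
Suppose that the first assertion fails. Then for each $n$ there are a finite set $B_n$, a covering of $X_{B_n}$ with associated $F$--set $Y_n$, and a unit vector $\omega_n\in\ell^2(Y_n)^S$ supported at depth greater than $n$, such that
\[
\|\delta\omega_n\|^2+\|d'\omega_n\|^2<1/n .
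\]
Form the ultraproduct of the Hilbert spaces $\ell^2(Y_n)$ along a non-principal ultrafilter. It carries a unitary representation $\pi$ of $F$. Call a bounded sequence $(v_n)$ \emph{deep} if the least depth of a point in the support of $v_n$ tends to infinity. Deep sequences form an $F$--invariant linear space. Let $\cH$ be the closure of its image in the ultraproduct.

A relator fixes every point of depth greater than $\ell$. Hence it fixes $v_n$ for all large $n$ whenever $(v_n)$ is deep. So the representation on $\cH$ factors through $\Gamma$.

We check that it is dominated by $V$. Let $w\in F$, and let $v\in\ell^2(Y_n)$ be supported at depth greater than the length of $w$. If $\rho(xw)$ exceeds this length, then path lifting shows that $y\mapsto yw$ is a bijection from the fiber over $x$ to the fiber over $xw$. It follows that $\pi(w)v$ is supported at positive depth, and that $\overline{\pi(w)v}(x)=\bar v(xw)$ for all $x$.

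Given a finitely supported probability measure $\mu$ on $\Gamma$, lift it to a finitely supported probability measure $\tilde\mu$ on $F$. For a deep sequence $(v_n)$ and large $n$, the triangle inequality gives $\overline{\pi(\tilde\mu)v_n}\leq\lambda_V(\mu)\bar v_n$ pointwise. Hence $\|\pi(\tilde\mu)v_n\|\leq\|\lambda_V(\mu)\|\,\|v_n\|$, as required.

By (b), the implication (\ref{noharm}) holds in $\cH$. But the sequence $(\omega_n)$ defines a unit vector $\omega\in\cH^S$ with $\delta\omega=0$ and $d'\omega=0$. This is a contradiction.

If $\Gamma$ has property (T), then (\ref{noharm}) holds in every unitary representation of $\Gamma$, and domination is not needed. The same argument then works when $X$ also varies with $n$. This proves the lemma. In that case $\kappa_0$, $\kappa$ and $L$ are all independent of $X$, so the last assertion of the theorem follows too.
\end{proof}

\begin{remark}
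Some hypothesis is needed for the extension property, even for semistable groups. In the plane with its square tiling, a 2--cochain with values $1$ and $-1$ on two distant squares and $0$ elsewhere has finitely supported primitives, but only large ones. So the conclusion of Corollary \ref{cofill} fails for $\Z^2$.
\end{remark}

We finish by comparing $H^2(G;\Z G)$ with $\ell^2$--cohomology. The proof exponentiates a real cochain and then applies the spectral gap. A similar device is used in degree one in \cite[Theorem 7.4]{ISW}.

\begin{proposition}\label{inject}
Let $G$ be an infinite, finitely presented group with property (T). Then $H^2(G;\Z G)\to H^2(G;\ell^2G)$ is injective. If $b_2^{(2)}(G)=0$, then $H^2(G;\Z G)=0$.
\end{proposition}

\begin{proof}
Let $X$ be the universal cover of a finite presentation complex $K$ of $G$. For any coefficient module $M$, the group $H^2(G;M)$ is the subgroup of $H^2(K;M)$ consisting of the classes which vanish on $\pi_2(K)$. Cochains on $K$ with coefficients in $\Z G$ are finitely supported integral cochains on $X$. Those with coefficients in $\ell^2G$ are square summable cochains on $X$.

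Let $z$ be a finitely supported integral 2--cochain with $z=d'\alpha$ for some square summable $\alpha$. We may take $\alpha$ to be real. Modulo $\Z$ it is a cocycle on the simply connected complex $X$. So there is $u\colon G\to\R/\Z$ with $du\equiv\alpha$. The function $v=e^{2\pi iu}$ satisfies $|dv|\leq2\pi|\alpha|$, so $dv$ is a square summable cocycle. Since $H^1(G;\ell^2G)=0$, there is a constant $c$ with $v-c\in\ell^2G$. As $G$ is infinite, $|c|=1$. After adding a constant to $u$ we may assume that $c=1$.

The lift $\tilde u$ of $u$ with values in $(-\frac12,\frac12]$ is then square summable. Hence $a=\alpha-d\tilde u$ is both integral and square summable, so it has finite support. Since $d'a=z$, injectivity follows.

Lemma \ref{gap}, with $B=\emptyset$ and $E=X$, shows that $d'$ is bounded below on $\ker\delta$. It vanishes on the orthogonal complement of $\ker\delta$, so its image is closed. Therefore $H^2(G;\ell^2G)$ is isomorphic to the Hilbert $G$--module of square summable 2--cycles on $X$ which are orthogonal to all finite 2--cycles. The von Neumann dimension of this module is $b_2^{(2)}(G)$, and a Hilbert $G$--module of dimension zero is trivial \cite{lueck}.
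\end{proof}

\end{document}
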